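\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lcal}{\mathcal L}
\newcommand{\ncal}{\mathcal N}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title[Nodal intersections in polygons]{Nodal intersections and complex zeros for all eigenfunctions of a polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^2$ be any polygon and let $H\subset\Omega$ be an analytic arc which is not a line segment. We prove that the normalized Dirichlet or Neumann eigenfunctions $\phi_\lambda$ satisfy
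$$\|\phi_\lambda\|_{L^2(H)}\ge e^{-o(\lambda)},\qquad \#\big(H\cap\{\phi_\lambda=0\}\big)\le\Big(\frac{|H|}{\pi}+o(1)\Big)\lambda .$$
There is no dynamical hypothesis and no exceptional subsequence. In particular, only straight arcs lie in infinitely many nodal sets, as Bourgain and Rudnick proved for the flat torus. Unless the angles between the sides of $\Omega$ are all multiples of $\pi/4$ or all multiples of $\pi/6$, we prove two further results. An analytic arc is good in the sense of Toth and Zelditch unless infinitely many eigenfunctions vanish on it. The complex zeros of the full sequence of eigenfunctions obey Zelditch's ergodic limit law, even when the billiard is not ergodic.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a polygon, that is, a bounded domain whose boundary consists of finitely many disjoint simple closed polygonal curves. We consider real eigenfunctions
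$$-\Delta\phi_\lambda=\lambda^2\phi_\lambda\ \text{ in }\Omega,\qquad \|\phi_\lambda\|_{L^2(\Omega)}=1,\qquad\lambda>0,$$
with Dirichlet or with Neumann boundary conditions. No basis is chosen in multiple eigenspaces. Given a compact real-analytic arc $H\subset\Omega$ of length $|H|$, we study the intersection number
$$n(\lambda,H)=\#\{x\in H:\phi_\lambda(x)=0\}.$$
Following Toth and Zelditch \cite{TZ1}, $H$ is called \emph{good} if
\begin{equation}\label{good}
\|\phi_\lambda\|_{L^2(H)}\ge e^{-C\lambda}
\end{equation}
for some $C$ and all eigenfunctions with $\lambda$ large. They proved that $n(\lambda,H)=O(\lambda)$ for good curves in piecewise analytic domains.

The difficulty lies in verifying \eqref{good}. It fails if $H$ is \emph{persistent}, meaning that eigenfunctions with arbitrarily large $\lambda$ vanish on $H$. An axis of symmetry is an example. Bourgain and Rudnick \cite{BR1} asked which curves are persistent. Toth and Zelditch \cite{TZ2} asked which curves fail to be good, and whether eigenfunctions must then vanish on them.

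On the standard flat torus, Bourgain and Rudnick \cite{BR1,BR2} used lattice point estimates to show that curved arcs are good, with a uniform lower bound. Jung \cite{Ju} treated circles and closed horocycles on hyperbolic surfaces. Wu and Xiao \cite{WX} recently found nongeodesic persistent curves on analytic tori arbitrarily close to a flat one. For plane domains, El-Hajj and Toth \cite{ET} proved that positively curved analytic curves in convex domains are good along quantum ergodic sequences. The criterion of \cite{TZ2} likewise omits a subsequence of density zero.

For polygons these results leave most of the problem open. A rational polygon is never ergodic. Many irrational polygons are ergodic \cite{KMS,OA}, and if they are convex then \cite{ET} and \cite{ZZ} cover a subsequence of density one. For individual eigenfunctions, one knows that a fixed amount of mass lies near the vertices \cite{HHM}. On other open sets, unique continuation gives a lower bound $e^{-C\lambda}$.

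Our first theorem settles the question for curved arcs in all polygons.

\begin{theo}\label{thm1}
Let $\Omega$ be a polygon and let $H\subset\Omega$ be an analytic arc which is not a line segment. For every $\epsilon>0$ there is $\lambda_\epsilon$ such that every eigenfunction with $\lambda\ge\lambda_\epsilon$ satisfies
$$\|\phi_\lambda\|_{L^2(H)}\ge e^{-\epsilon\lambda}\qquad\text{and}\qquad n(\lambda,H)\le\Big(\frac{|H|}{\pi}+\epsilon\Big)\lambda .$$
In particular $H$ is good and is not persistent.
\end{theo}

It follows that $\|\phi_\lambda\|_{L^2(U)}\ge e^{-o(\lambda)}$ for every nonempty open $U\subset\Omega$. No smaller universal constant can replace $1/\pi$, as one sees from the Neumann eigenfunctions $\cos\lambda x_1$ of a rectangle and a nearly horizontal arc.

We call $\Omega$ \emph{crystallographic} if the angles between its sides (adjacent or not) are all multiples of $\pi/4$, or are all multiples of $\pi/6$. For all other polygons we can treat straight arcs too.

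\begin{theo}\label{thm2}
Let $\Omega$ be a polygon which is not crystallographic, and let $H\subset\Omega$ be any analytic arc. Let $\ncal_\lambda$ be the space of eigenfunctions with eigenvalue $\lambda^2$ that vanish on $H$. There is $C=C(\Omega,H)$ such that every eigenfunction satisfies
\begin{equation}\label{distbound}
\|\phi_\lambda\|_{L^2(H)}\ge e^{-C\lambda}\,\dist_{L^2(\Omega)}(\phi_\lambda,\ncal_\lambda).
\end{equation}
Thus $H$ is good if and only if it is not persistent. Moreover, each eigenfunction either vanishes identically on $H$ or has $n(\lambda,H)\le C\lambda$.
\end{theo}

Our last result concerns the holomorphic continuation $\phi_\lambda^\C$ of $\phi_\lambda$ to the tube
$$\Omega^\C=\{x+iy:\ x\in\Omega,\ |y|<\tfrac1{20}\dist(x,\partial\Omega)\}.$$

\begin{theo}\label{thm3}
Let $\Omega$ be a polygon which is not crystallographic. Along every sequence of eigenfunctions with $\lambda\to\infty$,
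$$\lambda^{-1}\log|\phi_\lambda^\C(z)|\longrightarrow|\Im z|\qquad\text{in }L^1_{loc}(\Omega^\C).$$
If $q$ is the arclength parametrization of an analytic arc in $\Omega$ which is not a line segment, then also
$$\lambda^{-1}\log|\phi_\lambda^\C(q(t))|\longrightarrow|\Im q(t)|$$
in $L^1_{loc}$ of a complex neighbourhood of the parameter interval.
\end{theo}

By the Poincar\'e--Lelong formula, the complex nodal currents divided by $\lambda$ converge to $\frac i\pi\partial\bar\partial|\Im z|$. Zelditch \cite{Ze} proved this law for a subsequence of density one on closed analytic manifolds with ergodic geodesic flow. Theorem \ref{thm3} gives it for all eigenfunctions of, for instance, the regular pentagon. On a curved arc, the complex zeros have the limit distribution $\frac1{2\pi}\Delta_t|\Im q(t)|$, whose singular part is $\frac1\pi dt$ on the real axis. The distribution of these zeros in a full neighbourhood of the real curve was left open in \cite{ET}.

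\begin{rem}
Some restriction on the angles is needed in Theorems \ref{thm2} and \ref{thm3}. In the unit square the eigenfunctions $\sin(\pi mx_1)\sin(\pi x_2)$ violate the conclusion of Theorem \ref{thm3}. They also violate \eqref{good} on the line $x_1=a$ if $a$ is an irrational number which is sufficiently well approximated by rationals, although no Dirichlet eigenfunction vanishes there. We do not treat segments in crystallographic polygons. We also obtain no rate for the $o(\lambda)$ in Theorem \ref{thm1}, and no lower bound for the number of real intersections.
\end{rem}

\subsection{Outline of the proof of Theorem \ref{thm1}}
Double $\Omega$ to obtain a flat surface with cone points, and fix a sequence of eigenfunctions. We call a geodesic \emph{dark} if the sequence is microlocally exponentially small along it. The dark vectors form the complement of the analytic microsupport \cite{Sj}. As in \cite{ET}, the complex points of a curved arc detect the geodesics which nearly glance it. Hence exponential smallness on $H$ produces a dark geodesic.

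The main point is that a single dark geodesic forces \emph{every} cone point to be \emph{transparent}: near the cone point, the eigenfunctions are exponentially close to smooth solutions of the Helmholtz equation in the plane. The proof has three steps.
\begin{itemize}
\item[(i)] If two rays issuing from a cone point at angle $\pi$ from each other are dark, then the point is transparent. This rests on the one-sidedness of a certain Fourier series.
\item[(ii)] If one ray from the cone point is dark, then such a pair exists. This is a counting argument for rectangles free of cone points.
\item[(iii)] If any geodesic is dark, then each cone point has a dark ray.
\end{itemize}
When all cone points are transparent, we show that the support of a defect measure is invariant under parallel transport. Smallness on $H$ makes it invariant under reflection in $H$ as well. Since $H$ is curved, the support is then all of phase space, and no geodesic can be dark.

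\subsection{Outline of the proofs of Theorems \ref{thm2} and \ref{thm3}}
If the eigenfunctions have almost no monodromy around the cone points, and if this smallness propagates, then they are almost invariant under the holonomy group of the surface. In the noncrystallographic case this group contains very short translations of controlled word length, which gives a contradiction. This argument and the invariance under parallel transport exclude dark geodesics and prove Theorem \ref{thm3}. For Theorem \ref{thm2}, a cone point with monodromy forces the approximate local symmetries of the sequence to form a finite equivalence relation. Averaging over it produces eigenfunctions which vanish exactly on $H$.

Throughout, $C,c,N$ denote positive constants which may change between occurrences.

\section{Analytic continuation and dark vectors}

\subsection{Flat surfaces}
Gluing two copies of $\Omega$ along the boundary gives a closed connected oriented flat surface $X$ with a finite set $\Sigma\neq\emptyset$ of cone points. Dirichlet and Neumann eigenfunctions extend to odd and even eigenfunctions of the Friedrichs Laplacian on $X$; see \cite{HHM}. Our proofs apply to any such surface $X$.

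Put $X^*=X\setminus\Sigma$. The eigenfunctions are the bounded solutions of $(\Delta+\lambda^2)u=0$ on $X^*$. They satisfy $\|u\|_\infty\le C\lambda\|u\|_2$ by the Nash inequality, since $X$ is bi-Lipschitz to a smooth surface. A \emph{geodesic} is a straight line in $X^*$, and it stops if it reaches $\Sigma$. A \emph{ray} from $A\in\Sigma$ is a geodesic issuing from $A$. Charts are isometric, and in a chart we write points of the unit tangent bundle $SX^*$ as $(x,\omega)$ with $\omega=(\cos\theta,\sin\theta)$.

Let $\Gamma$ be the holonomy group of a developing map $\operatorname{dev}$ of $X^*$, and let $\Gamma_0\subset S^1$ be the group of rotational parts of its elements. For the double of $\Omega$, the group $\Gamma_0$ is generated by the rotations through twice the angles between sides. So $\Omega$ is crystallographic exactly when $\Gamma_0$ has order $1,2,3,4$ or $6$, and we take this as the definition for general $X$. Note that
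\begin{equation}\label{nofix}
\Gamma\text{ has no fixed point in }\R^2 .
\end{equation}
Indeed, if $o$ were fixed, then $|\operatorname{dev}-o|^2$ would define a continuous function on $X$ with no local maximum.

A \emph{leaf} is the set of all parallel transports of a unit vector along paths in $X^*$. With its own topology it is a connected covering surface of $X^*$, on which the geodesic flow is a straight line flow and preserves area. If $\Gamma_0$ is infinite, every leaf is dense in $SX^*$. The closure of a union of leaves is a union of leaves.

\subsection{Fourier--Bessel expansions}
Let $h=h_j\to0$. We suppress the index $j$, and write $h=\lambda^{-1}$ for eigenfunctions. A \emph{wave} on an open set is a sequence of solutions of $(h^2\Delta+1)u=0$ which is locally $O(h^{-N})$. A sequence is \emph{small} if it is $O(e^{-c/h})$ for some $c>0$. For functions this refers to the supremum norm unless another norm is named.

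We often use the two-constants theorem. If $f$ is holomorphic on a domain $W\subset\C$, with $|f|\le M$ on $W$ and $|f|\le m\le M$ on a given disc or segment in $W$, then $|f|\le m^\vartheta M^{1-\vartheta}$ on each compact subset, with $\vartheta>0$ independent of $f$.

Let $u$ be a solution with $|u|\le M$ on the cone $\{0<r\le R,\ \varphi\in\R/\alpha\Z\}$. Then
\begin{equation}\label{FB}
u(r,\varphi)=\sum_{\mu\in\frac{2\pi}{\alpha}\Z}c_\mu J_{|\mu|}(r/h)e^{i\mu\varphi}.
\end{equation}

\begin{lem}\label{bessel}
With $C=C(\alpha,R)$, the following hold for $h\le1$ and complex $r$ with $|\arg r|\le\pi$.
\begin{itemize}
\item[(a)] $|c_\mu|\le CMh^{-1/3}$ for $|\mu|\le R/h$.
\item[(b)] The absolute values of the terms of \eqref{FB} with $|\mu|>R/h$ sum to at most $CMe^{-R/h}$ when $|r|e^{|\Im\varphi|}\le R/10$.
\item[(c)] $|u(r,\varphi)|\le CMh^{-2}e^{|\Im r|/h}$ for real $\varphi$ and $|r|\le R/10$.
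\end{itemize}
\end{lem}

\begin{proof}
We use three classical facts for $\nu\ge0$ (see \cite{Wa}): $J_\nu(\nu)\ge c(1+\nu)^{-1/3}$; the function $x^{-\nu}J_\nu(x)$ decreases on $(0,\nu]$; and
$$|J_\nu(z)|\le\min\big\{1,(e|z|/2\nu)^\nu\big\}\,e^{|\Im z|}.$$
The bound with $1$ follows from the real case by Phragm\'en--Lindel\"of. Put $\nu=|\mu|$. We have $|c_\mu J_\nu(r/h)|\le M$ for $0\le r\le R$, and $r=h\nu$ gives (a). For $\nu>R/h$, the choice $r=R$ gives $|c_\mu|\le CM\nu^{1/3}(h\nu/R)^\nu$. The corresponding term in (b) is therefore at most $CM\nu^{1/3}(e/20)^\nu e^{R/10h}$, and (b) follows. Part (c) follows from (a) and (b).
\end{proof}

At a regular point $x$ we have $\alpha=2\pi$, and the terms of \eqref{FB} are entire functions of $z\in\C^2$. Taking $x$ as the origin, $re^{\pm i\varphi}=z_1\pm iz_2$. So $u$ continues holomorphically to $|z-x|<R/20$, and (c) with imaginary $r$ gives
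\begin{equation}\label{tube}
|u(x+iy)|\le Ch^{-2}e^{|y|/h}\sup_{D(x,R)}|u|,\qquad|y|<R/20 .
\end{equation}
We call the set of these points $x+iy$ the \emph{tube}. The operator $S=-ih(\partial_1-i\partial_2)$ acts on solutions, with inverse $-ih(\partial_1+i\partial_2)$, and the recurrence relations for Bessel functions give
\begin{equation}\label{Sn}
|S^nu(x)|=|c_n|,\qquad n\in\Z .
\end{equation}

\subsection{Dark vectors}

\begin{defn}
A nonreal point of the tube is \emph{dark} for a wave $u$ if $e^{-|\Im z|/h}u(z)$ is small on a neighbourhood of that point.
\end{defn}

The next two lemmas are forms of standard facts about analytic microsupports \cite{Sj,HT}. We include direct proofs.

\begin{lem}\label{dark}
\begin{itemize}
\item[(a)] Whether $x-is\omega$, $s>0$, is dark depends only on the oriented geodesic through $(x,\omega)$. In that case we call this geodesic and its tangent vectors dark.
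\item[(b)] A dark vector is not in the semiclassical wave front set of $u$. Hence it is not in the support of any defect measure of $u$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Choose coordinates in which the geodesic is the first axis and $\omega=(1,0)$. The set of $z_1$ with $\Im z_1<0$ and $(z_1,0)$ in the tube is connected. For $z_1$ in a compact part of it and $|z_2|$ sufficiently small, $0\le|\Im z|+\Im z_1\le C|z_2|^2$. By \eqref{tube},
\begin{equation}\label{quad}
|e^{-iz_1/h}u(z)|\le h^{-N}e^{C|z_2|^2/h}.
\end{equation}
If the left side is small near one point $(z_1,0)$, the two-constants theorem in $z_1$ bounds it by $e^{(-c+C|z_2|^2)/h}$ near any other.

(b) Let $(x_0,\omega)$ be dark, and fix a sufficiently small $s_0>0$. For real $y$ near $x_0$, the function $e^{-i\zeta/h}u(y+\zeta\omega)$ is $O(h^{-N})$ on the half-disc $|\zeta|<2s_0$, $\Im\zeta<0$. It is small on a fixed disc about $-is_0$, whose harmonic measure at $-is$ is at least a constant times $s$. Hence
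$$|u(y-is\omega)|\le h^{-N}e^{(1-c)s/h},\qquad0\le s\le s_0 .$$
Consider the FBI transform $\int e^{-iy\cdot\xi/h-(y-x)^2/2h}\chi(y)u(y)\,dy$, where $\chi$ is a cutoff equal to $1$ near $x_0$. Move the contour to $y-is\psi(y)\omega$, where $0\le\psi\le1$ is supported close to $x_0$ and $\psi(x_0)=1$. At $(x,\xi)=(x_0,\omega)$ the integrand is at most
$$h^{-N}\exp\Big(\frac{-cs\psi+s^2\psi^2/2-|y-x_0|^2/2}{h}\Big).$$
This is small if $0<s<\min(c,s_0)$, and remains so for $(x,\xi)$ near $(x_0,\omega)$. The FBI characterization of the wave front set \cite[Chapter 13]{Zw} gives (b).
\end{proof}

The dark vectors form an open set. For real $u$ this set is invariant under $\omega\mapsto-\omega$, because $u(\bar z)=\overline{u(z)}$. By \eqref{tube}, two waves whose difference is small on a real open set have the same dark vectors over it.

\begin{lem}\label{curve}
Let $q$ be a holomorphic curve in the tube with $\det(q'(t_0),\Im q(t_0))\neq0$. If $e^{-|\Im q(t)|/h}u(q(t))$ is small near $t_0$, then $q(t_0)$ is dark.
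\end{lem}

\begin{proof}
After a real motion, $q(t_0)=(-is,0)$ with $s>0$, and $q_2'(t_0)\ne0$. So the curve is a graph $z_1=g(z_2)$. Use the coordinates $y_1=z_1-g(z_2)$, $y_2=z_2$ on the set where $d(y):=r-|y_1|-|y_2|>0$. The function $f=e^{-iz_1/h}u$ satisfies $\partial_{y_1}f=\frac{ih}2\Delta_zf$, so that
$$f=f_0+Lf,\qquad f_0(y)=f(0,y_2),\qquad Lf(y)=\frac{ih}2\int_0^{y_1}(\Delta_zf)(\sigma,y_2)\,d\sigma .$$
We use Nagumo's norms $\|F\|_k=\sup d^k|F|$. Cauchy's estimate on discs of radius $d/(k+1)$ gives $\|\partial_{y_i}F\|_{k+1}\le e(k+1)\|F\|_k$. Radial integration gives $\|\int_0^{y_1}F\|_{k+1}\le(k+1)^{-1}\|F\|_{k+2}$. Therefore
$$\|LF\|_{k+1}\le C_1h(k+1)\|F\|_k,$$
with $C_1$ independent of $k$ and of small $r$. Let $n=\lfloor r/(2eC_1h)\rfloor$. For $k\le n$ we get $|L^kF|\le e^{-k}\|F\|_0$ on $\{d\ge r/2\}$. On this set, $f=\sum_{k<n}L^kf_0+L^nf$ and \eqref{quad} give
$$|f|\le2\|f_0\|_0+e^{-n}h^{-N}e^{Cr^2/h}.$$
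Both terms are small if $r$ is fixed and sufficiently close to $0$.
\end{proof}

Suppose that $q$ parametrizes a real arc by arclength, with curvature $\kappa$. The Frenet formulas give
\begin{equation}\label{frenet}
|\Im q(\tau+i\sigma)|=|\sigma|+O(|\sigma|^3),\qquad|\det(q',\Im q)(\tau+i\sigma)|=|\kappa(\tau)|\sigma^2+O(|\sigma|^3).
\end{equation}
The determinant is real-analytic. If the arc is not a segment, it is therefore nonzero on a dense open set of complex parameters.

\subsection{Transparent cone points}\label{secdiscs}

\begin{defn}
Let $u$ be a sequence of functions on $X$. A cone point $A$, with polar coordinates $(r,\varphi)$, is \emph{transparent} for $u$ if there is a wave $w_A$ on a plane disc $D(0,r_0)$ such that
$$u(r,\varphi)-w_A(re^{i\varphi})$$
is small in $L^2(\{r<r_0,\ |\varphi|<\Phi\})$ for every $\Phi$.
\end{defn}

Here $\varphi$ ranges over $\R$, so $w_A$ approximates $u$ on every sheet of the developing map. The key fact is the following proposition, whose proof we postpone to Section \ref{corners}.

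\begin{prop}\label{key}
Let $u$ be a sequence of real normalized eigenfunctions on $X$. If some ray from $A\in\Sigma$ is dark, then $A$ is transparent.
\end{prop}

We use one radius $r_0$ for all cone points, so small that the balls $B(A,r_0)$ are disjoint cones. For $\epsilon\le r_0/10$, the Euclidean disc of radius $\epsilon$ about $x\in X^*$ can be read in two ways. If $\dist(x,\Sigma)>\epsilon$, it is immersed in $X^*$ by $\exp_x$. If $x$ is within $r_0/2$ of a transparent point $A$, it is a disc in the plane of $w_A$. When both readings apply, they give the same dark vectors and the same defect measures over the disc. We use whichever is available.

\section{Invariant measures and parallel transport}

We call a finite measure $m$ on $SX^*$ \emph{transparent} if it is invariant under the geodesic flow and, near each cone point, it is the pullback under $(r,\varphi)\mapsto re^{i\varphi}$, $\varphi\in\R$, of a finite invariant measure over a plane disc.

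Fix a smooth radial $\chi\ge0$ with integral $1$ which is positive exactly on the open unit disc, and let $\chi_\epsilon=\epsilon^{-2}\chi(\cdot/\epsilon)$. For transparent $m$ and sufficiently small $\epsilon$, define a measure on each circle $S_xX^*$ by
\begin{equation}\label{smooth}
m_x^\epsilon(d\theta)=\int\chi_\epsilon(y-x)\,m(dy,d\theta).
\end{equation}
Near a cone point the integral is taken in the plane disc. This family is smooth in $x$, and it and its derivatives have total variation bounded uniformly on $X^*$. Invariance gives $\omega\cdot\nabla_xm_x^\epsilon=0$.

The proof of the next lemma uses the identity between successive angular modes that goes back to Guillemin and Kazhdan \cite{GK}. On flat cone surfaces it was applied to invariant functions by Forni and Moll \cite{FM} and in \cite{OA}.

\begin{lem}\label{parallel}
If $m$ is transparent and gives every leaf measure zero, then $\supp m$ is a union of leaves.
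\end{lem}

\begin{proof}
In an oriented chart put $f_n(x)=\int e^{in\theta}m^\epsilon_x(d\theta)$. Since $\omega\cdot\nabla=e^{i\theta}\partial+e^{-i\theta}\bar\partial$, we have
$$\partial f_{n+1}+\bar\partial f_{n-1}=0 .$$
A change of chart multiplies $f_n$ by a unimodular constant. Hence $f_n\,d\bar f_n$ is a globally defined bounded form on $X^*$. Stokes' theorem gives $\int_X|\partial f_n|^2=\int_X|\bar\partial f_n|^2=:E_n$, and so $E_{n+1}=E_{n-1}$.

The numbers $\partial f_n(x)$ are the Fourier coefficients of the measure $\partial m_x^\epsilon$, which has no atoms. By Wiener's lemma and dominated convergence, the Ces\`aro means of $E_n$ tend to $0$. Thus all $E_n$ vanish, and $m_x^\epsilon$ is independent of $x$ in each chart. Letting $\epsilon\to0$, we see that $m$ is invariant under translations in each chart.
\end{proof}

\begin{prop}\label{alltrans}
If a sequence of real normalized eigenfunctions on $X$ has a dark vector, then all cone points are transparent.
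\end{prop}

\begin{proof}
Let $\Sigma_0$ be the set of cone points with no dark ray. The other cone points are transparent by Proposition \ref{key}, so it suffices to show that $\Sigma_0=\emptyset$.

Let $U$ be the set of $(x,\omega)\in SX^*$ such that $\dist(x,\Sigma_0)>\epsilon$ and all vectors $(y,\omega)$ with $|y-x|\le\epsilon$ are dark, the disc being read as in \S\ref{secdiscs}. This set is open, and it is nonempty if $\epsilon$ is sufficiently small.

We claim that $U$ is invariant. Let $\gamma$ be a geodesic with direction $\omega$, and suppose that $\dot\gamma(t_n)\in U$ with $t_n\to t$, $t_n\ne t$. If $\gamma(t)$ were at distance exactly $\epsilon$ from some $A\in\Sigma_0$, we could develop the cone with $A$ at the origin. The point $(t_n-t)\omega$ would then lie in the closed disc about $\gamma(t_n)$. Since $\omega$ is radial at that point, $A$ would have a dark ray. So $\dist(\gamma(t),\Sigma_0)>\epsilon$. Each vector $(y,\omega)$ over the disc about $\gamma(t)$ now flows in time $t_n-t$ to a vector over the disc about $\gamma(t_n)$, and is dark by Lemma \ref{dark}. Thus $\{t:\dot\gamma(t)\in U\}$ is closed as well as open, which proves the claim.

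Let $m$ be Liouville measure restricted to $U$. It vanishes near $\Sigma_0$. Near any other cone point $A$, it is the pullback of the invariant measure defined in the same way from $w_A$. So $m$ is transparent. By Lemma \ref{parallel} its support contains a leaf, and therefore projects onto $X^*$. Hence $\Sigma_0=\emptyset$.
\end{proof}

Defect measures may charge individual leaves, and for these we use an observability argument on cylinders due to Burq and Zworski \cite{BZ}. We allow complex quasimodes, which will be needed in Section \ref{sec5}.

\begin{prop}\label{support}
Let $u$ be a sequence on $X$ with $\|u\|_{L^2}=1$ such that $(h^2\Delta+1)u$ is small in $L^2(X^*)$ and all cone points are transparent. Then the support of every defect measure $m$ of $u$ on $SX^*$ is a nonempty union of leaves.
\end{prop}

\begin{proof}
The waves $w_A$ are bounded in $L^2$, and we may assume that they have defect measures too. These are invariant, so they have no mass over the origin. Hence no mass of $u$ escapes into $\Sigma$, and $m$ is a transparent probability measure.

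At most countably many leaves have positive measure. Near a cone point, their union is the pullback of the set of plane vectors with direction in a countable set. So the restriction of $m$ to the complement of these leaves is transparent, and Lemma \ref{parallel} applies to it. It remains to prove that $\lcal\subset\supp m$ for each leaf $\lcal$ with $m(\lcal)>0$.

Put $\rho=r_0/10$, let $\epsilon<\rho/4$, and define $f(x,\omega)=m_x^\epsilon(\{\omega\})$ on $\lcal$. This function is smooth, nonnegative and constant along geodesics, and it is not identically zero. Its integral over $\lcal$ is at most $\int_Xm_x^\epsilon(S^1)\,dx<\infty$. It suffices to show that $f>0$ everywhere, for each such $\epsilon$. If this fails, let $\xi_0\in\lcal$ be a boundary point of $\{f>0\}$.

\emph{Step 1: a closed geodesic.} Arbitrarily near $\xi_0$ there is a flow box in $\lcal$ on which $f>a>0$ and $f$ is strictly monotone transversally. The invariant set $\{f>a\}$ has finite area, and almost every geodesic in it avoids $\Sigma$. By Poincar\'e recurrence some geodesic leaves the box and returns to it. It returns with the same value of $f$, so it is closed. We obtain a closed geodesic $\gamma$, of some length $\ell$, with $f>0$ along it and with $\dot\gamma(0)$ as near $\xi_0$ as we wish.

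\emph{Step 2: a quasimode on a cylinder of fixed width.} Cover $\R/\ell\Z$ by finitely many intervals $T$ of length at most $\rho$. If $\dist(\gamma(T),\Sigma)\ge2\rho$, the rectangle $T\times(-\rho,\rho)$ is immersed in $X^*$ along $\gamma$, and we pull back $u$. Otherwise $\gamma(T)$ is near some $A\in\Sigma$. We then develop $\gamma|_T$ into the plane of $w_A$, and restrict $w_A$ to the rectangle about it.

On overlaps these functions have small differences in $L^2$, and hence locally in $H^2$ by elliptic estimates. A partition of unity in $t$ therefore gives a function $v(t,p)$ on $(\R/\ell\Z)\times(-\rho,\rho)$, bounded in $L^2$, such that $(\Delta+h^{-2})v$ is locally small in $L^2$. The part of its defect measure in the direction $\partial_t$ has the form $dt\otimes m_0(dp)$. Since $f(\xi_0)=0$, the measure $m_0$ vanishes on a closed interval $I_1\subset I_2:=[-\rho/2,\rho/2]$ of positive length. Since $f>0$ along $\gamma$, we have $m_0((-\epsilon,\epsilon))>0$.

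\emph{Step 3: observability.} Let $I_3=[-3\rho/4,3\rho/4]$. For every $\delta>0$ there is $C_\delta$ such that
\begin{equation}\label{ode}
\|g\|_{L^2(I_2)}^2\le C_\delta\|g\|_{L^2(I_1)}^2+\delta\|g\|_{L^2(I_3)}^2+C_\delta\|g''+Eg\|_{L^2(I_3)}^2
\end{equation}
for all $g\in H^2(I_3)$ and all $E\in\R$. For $E\le-K(\delta)$, this follows on multiplying $g''+Eg$ by $\psi^2\bar g$, with $\psi$ a cutoff, and integrating. For $E\ge-K(\delta)$, the homogeneous solutions have uniformly comparable norms on $I_1$ and $I_2$, and the Duhamel kernel $\sin(\sqrt Ep)/\sqrt E$ is uniformly bounded.

Apply \eqref{ode} to the Fourier coefficients in $t$ of $\psi((hD_t-1)/\eta)v$, where now $\psi\in C_0^\infty(\R)$ and $\psi(0)=1$, and sum. Letting $h\to0$ and then $\eta\to0$ gives $m_0((-\epsilon,\epsilon))\le\delta\,m_0(I_3)$ for every $\delta$. This contradicts Step 2.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

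\subsection{The lower bound}
Suppose that it fails. Then there is a sequence $u$ of real normalized eigenfunctions on $X$ which is small in $L^2(H)$. We shorten $H$ so that its curvature does not vanish and it lies in a flat disc $D$. Let $q$ be its arclength parametrization.

The derivative of $u\circ q$ is polynomially bounded, so $u\circ q$ is small on the real interval. By \eqref{tube} and the two-constants theorem, it is small on a complex neighbourhood of the midpoint, since the harmonic measure of the interval is close to $1$ there. By \eqref{frenet} and Lemma \ref{curve}, there is a dark vector.

Pass to a subsequence with a defect measure $m$. By Propositions \ref{alltrans} and \ref{support}, $\supp m$ is a nonempty union of leaves. Over $D$ it therefore equals $D\times E$, with $E\subset S^1$ closed and nonempty.

We recall why $m$ obeys the law of reflection at $H$ (compare \cite{GL}). In Fermi coordinates $(t,n)$ about $H$, let $B=b(t,n,hD_t)$, with $b$ supported near a point $(t_0,0,\sigma_0)$ where $|\sigma_0|<1$. Apply Green's formula on $\{n>0\}$ to $h^{-1}\langle[h^2\Delta,B]u,u\rangle$. Each boundary term contains $u|_H$ or $Bu|_H$, so it is small. Thus the derivative of $b$ along the flow has $m$-integral zero over $\{n>0\}$. By invariance, the incoming and outgoing fluxes of $m$ through $H$ are the same measure in the variables $(t,\sigma)$.

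Hence $E$ is invariant under reflection in each tangent direction of $H$. Products of two such reflections give all sufficiently small rotations, so $E=S^1$. Then $\supp m=SX^*$, and the existence of a dark vector contradicts Lemma \ref{dark}(b).

In particular, taking for $H$ a circular arc, we have shown that
\begin{equation}\label{notsmall}
\text{no sequence of normalized eigenfunctions is small on a nonempty open set.}
\end{equation}

\subsection{The intersection bound}
Let $L=|H|$, and extend $q$ to a connected complex neighbourhood of $[0,L]$. Given any sequence of eigenfunctions, put $v_h(t)=h\log|u(q(t))|$. These functions are subharmonic and satisfy $v_h\le|\Im q|+o(1)$. By the lower bound, applied to subarcs, their supremum on every real interval tends to $0$.

By the compactness theorem for subharmonic functions and Hartogs' lemma \cite[Theorems 3.2.12, 3.2.13]{Ho}, a subsequence converges in $L^1_{loc}$ to a subharmonic $v\le|\Im q|$ whose supremum on every real interval is $0$. By upper semicontinuity, $v=0$ on the real axis. Let $\varrho=\frac1{2\pi}\Delta v$. Along the subsequence,
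$$\limsup\ h\,n(\lambda,H)\le\varrho([0,L]).$$
For real $\tau$, Jensen's formula and \eqref{frenet} give
$$\int_0^r\varrho(D(\tau,s))\frac{ds}s=\frac1{2\pi}\int_0^{2\pi}v(\tau+re^{i\theta})\,d\theta\le\frac{2r}\pi+O(r^3).$$
Integrating over $\tau\in[-r,L+r]$ yields $2r\varrho([0,L])\le(L+2r)(2r/\pi+O(r^3))$. Letting $r\to0$, we get $\varrho([0,L])\le L/\pi$. Since the sequence was arbitrary, the theorem follows. \qed

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}\label{sec5}

In this section $u$ is a sequence of real normalized eigenfunctions on $X$. We call a sequence \emph{negligible} if it is $O(e^{-C/h})$ for every $C$. By \eqref{tube} and the two-constants theorem, a wave on a connected set which is negligible near one point is negligible on all compact subsets. The corresponding statement for small waves is false in general, as Gaussian beams show.

A \emph{frame} is a germ at $0$ of an isometric immersion $f$ of the plane into $X^*$. Let $\beta$ be a polygonal path in the plane starting at $0$. If $f$ can be continued along $\beta$ without reaching $\Sigma$, we call $\beta$ \emph{admissible} for $f$, and write $f\beta$ for the resulting germ, recentred at $0$ by a translation. The points of the plane at which some continuation of $f$ reaches $\Sigma$ form a countable set $Z_f$.

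\subsection{Monodromy and holonomy}
In the next lemma, the word \emph{tiny} stands throughout for small, or throughout for negligible. We write $f\approx f'$ if $u\circ f-u\circ f'$ is tiny near $0$.

\begin{lem}\label{holonomy}
Suppose that
\begin{itemize}
\item[(i)] at every cone point, $u(r,\varphi+2\pi)-u(r,\varphi)$ is locally tiny in $0<r<r_0$;
\item[(ii)] if $f'$ is a continuation of an oriented frame $f$ and $f\approx f'$, then $f\beta\approx f'\beta$ for every path $\beta$ admissible for both.
\end{itemize}
Then $X$ is crystallographic.
\end{lem}

\begin{proof}
\emph{Step 1: $f\beta\approx f$ for closed admissible $\beta$.} Suppose first that $\beta$ is a triangle of diameter less than $r_0/4$. Either $f\beta=f$, or $f\beta$ arises from $f$ by $\varphi\mapsto\varphi\pm2\pi$ at a cone point, and (i) applies.

A general closed polygonal path is reduced to a point by finitely many insertions or deletions of such triangles and of segments traversed back and forth. Since $Z_f$ is countable, all the paths involved are admissible for almost every translate of $f$ close to $f$. By (ii), each move preserves the final frame up to $\approx$. This proves the claim for a translate of $f$, and (ii) gives it for $f$.

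\emph{Step 2: invariance under $\Gamma$.} Let $f$ be defined on $D(0,2\rho)$, put $w=u\circ f$, and normalize the developing map by $f$. Let $g\in\Gamma$ satisfy $|g(0)|<\rho/10$. Develop a polygonal loop with holonomy $g$, and close it by the segment from $g(0)$ to $0$. The resulting path $\beta$ has $f\beta=f\circ g^{-1}$. By Step 1 and (ii), $w\circ g^{-1}-w$ is tiny on $D(0,3\rho/2)$.

\emph{Step 3: short translations.} Identify $\R^2$ with $\C$, and suppose that $X$ is not crystallographic. Then there is a nonreal $\zeta\in\Gamma_0$ such that $0<|b|<1$, where $b=\zeta+\zeta^{-1}$ if $\Gamma_0$ has order $5$ and $b=\zeta-1$ otherwise. By \eqref{nofix}, some commutator in $\Gamma$ is a nonzero translation. The group of translations in $\Gamma$ is stable under multiplication by $\zeta^{\pm1}$, hence by $b$, so it is dense. Conjugating by translations, we find a rotation in $\Gamma$ with multiplier $\zeta$ and centre near $0$. Move the origin to this centre. Step 2 gives a tiny sequence $\delta$ and a vector $\tau$, with $0<|\tau|<(1-|b|)\rho/10$, such that
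$$|w(\zeta^{\pm1}x)-w(x)|\le\delta,\qquad|w(x+\tau)-w(x)|\le\delta,\qquad|x|\le\rho .$$

Put $\tau_k=b^k\tau$. Suppose that translation by $\tau_k$ changes $w$ by at most $e_k\ge\delta$ on $|x|\le\rho_k\le\rho$. Then the translations by $-\tau_k$ and $\zeta^{\pm1}\tau_k$ change it by at most $3e_k$ on $|x|\le\rho_k-|\tau_k|$. So we may take $e_{k+1}=6e_k$ and $\rho_{k+1}=\rho_k-2|\tau_k|$. It follows that the translations by $\tau_k$ and $\zeta\tau_k$ change $w$ by at most $6^{k+1}\delta$ on $|x|\le\rho/2$. By Taylor's formula,
$$|\nabla w|\le C(6/|b|)^k\delta+h^{-N}|b|^k\qquad\text{on }|x|\le\rho/2 .$$
For $k=\lfloor\eta/h\rfloor$, with $\eta>0$ sufficiently close to $0$, both terms are small. By interior estimates, $w=-h^2\operatorname{div}\nabla w$ is small near $0$. This contradicts \eqref{notsmall}.
\end{proof}

The following lemma supplies hypothesis (ii) for smallness. Its second half is a variant of Tur\'an's inequality for exponential sums with few terms.

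\begin{lem}\label{turan}
Suppose that $\Gamma_0$ is finite and all cone points are transparent. Then hypothesis {\rm(ii)} of Lemma \ref{holonomy} holds with tiny meaning small.
\end{lem}

\begin{proof}
The continuations of $f$ are the translation charts of a compact translation surface $Y$, which is a finite branched cover of $X$. Lift $u$ to $Y$. All cone points remain transparent, and the operator $S$ of \eqref{Sn} is globally defined on $Y^*$.

\emph{Step 1: an equation of low order.} We claim that there is $c>0$ with the following property. For each compact $Y'\subset Y^*$ and each sufficiently small $\epsilon>0$, there are polynomials $Q=Q_h$ of degree at most $d=\lfloor\epsilon/h\rfloor$ with
\begin{equation}\label{annih}
\max_{|z|=1}|Q(z)|=1,\qquad\sup_{Y'}|Q(S)u|=O(e^{-c/h}).
\end{equation}
Fix cutoffs $\chi_A$ supported in $B(A,r_0/2)$ and equal to $1$ near $A$, and a point $x_0$ outside their supports. Choose a normalized $Q$ satisfying the at most $d$ linear conditions $S^nQ(S)u(x_0)=0$, $|n|<d/2$. Put
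$$\tilde u=\Big(1-\sum_A\chi_A\Big)Q(S)u+\sum_A\chi_AQ(S)w_A .$$
By Lemma \ref{bessel}(a) and \eqref{Sn}, there is $c_0>0$ such that $Q(S)(u-w_A)$ and its derivatives are $O(e^{-c_0/h})$ on any given compact subset of $0<r<r_0$, once $\epsilon$ is sufficiently small. The constant $c_0$ depends neither on $\epsilon$ nor on the compact set. Thus $(h^2\Delta+1)\tilde u=O(e^{-c_0/h})$.

If $\|\tilde u\|_{L^2}\ge e^{-c_0/2h}$ along a subsequence, then Proposition \ref{support} applies to $\tilde u/\|\tilde u\|_{L^2}$. But this sequence is small near $x_0$, by the choice of $Q$ and Lemma \ref{bessel}(b) with $R=\epsilon/3$. This is a contradiction. So $\|\tilde u\|_{L^2}=O(e^{-c_0/2h})$, and interior estimates give \eqref{annih} with $c=c_0/3$.

\emph{Step 2: propagation.} Continue $w=u\circ f-u\circ f'$ along $\beta$. It is defined on discs of a fixed radius $2\rho$ about the points of $\beta$, and by \eqref{annih} we may assume that $Q(S)w=O(e^{-c/h})$ there. It suffices to prove that if $w$ is small near $x\in\beta$, then it is small on $D(x,\rho/30)$.

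Put $a_n=S^nw(x)$ and $K=\lfloor\rho/h\rfloor$. By Lemma \ref{bessel}(a), $a_n=O(h^{-N})$ for $0\le n\le K$. Moreover, there are $c_1,\eta>0$, independent of $\epsilon$, such that
$$a_n=O(e^{-c_1/h})\quad(0\le n\le\eta/h),\qquad S^nQ(S)w(x)=O(e^{-c_1/h})\quad(0\le n\le K).$$
Take $\epsilon<\min(\eta,\rho)$ and let $F(z)=\sum_{n=0}^Ka_nz^{-n}$. The coefficient of $z^{-n}$ in $QF$ is $O(h^{-1}e^{-c_1/h})$ for $-d\le n\le K-d$, and $O(h^{-N})$ for $K-d<n\le K$.

Let $\kappa_0=c_1/2\rho$. We can write $Q(z)=a\prod_k\frac{z-z_k}{1+|z_k|}$ with $|a|\ge1$. The average of $\log\frac{|e^\kappa-|z_k||}{1+|z_k|}$ over $\kappa\in[\kappa_0,2\kappa_0]$ is bounded below independently of $z_k$. So for some such $\kappa$ we have $|Q|\ge e^{-Cd}$ on $|z|=e^\kappa$. Cauchy's formula for $F$ on this circle gives, for $0\le n\le K/2$,
$$|a_n|\le h^{-N}e^{Cd}e^{\kappa K/2}\big(e^{-c_1/h}+e^{-\kappa K}\big)\le h^{-N}e^{(C\epsilon-c_1/4)/h},$$
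with $C$ depending only on $\kappa_0$. Choose $\epsilon<c_1/8C$. Since $w$ is real, $|a_{-n}|=|a_n|$. By \eqref{Sn} and Lemma \ref{bessel}(b) with $R=\rho/3$, $w$ is small on $D(x,\rho/30)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
We first show that no sequence of real normalized eigenfunctions has a dark vector. Otherwise all cone points are transparent, by Proposition \ref{alltrans}. If $\Gamma_0$ is infinite, leaves are dense, so every defect measure has full support by Proposition \ref{support}. This contradicts Lemma \ref{dark}(b). If $\Gamma_0$ is finite, transparency gives hypothesis (i) of Lemma \ref{holonomy} and Lemma \ref{turan} gives (ii). Then $X$ is crystallographic, contrary to our assumption.

The functions $h\log|u(z)|$ are plurisubharmonic and locally at most $|\Im z|+o(1)$. Suppose that they do not converge to $|\Im z|$. Then a subsequence tends locally uniformly to $-\infty$, or converges in $L^1_{loc}$ to a plurisubharmonic function which is less than $|\Im z|$ on an open set. In either case, Hartogs' lemma shows that this subsequence has a dark point, which is impossible.

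If convergence fails on the complexified arc, the same argument gives a subsequence for which $e^{-|\Im q|/h}u\circ q$ is small on an open set of parameters. By \eqref{frenet} and Lemma \ref{curve}, there is again a dark point. \qed

\subsection{Proof of Theorem \ref{thm2}}
For bounded $\lambda$, \eqref{distbound} holds because eigenspaces have finite dimension. By Theorem \ref{thm1} we may therefore assume that $H$ is a segment. If \eqref{distbound} fails, there is a sequence $u$ of real normalized eigenfunctions, with $\lambda\to\infty$ and $u\perp\ncal_\lambda$, which is negligible on $H$.

For frames of either orientation, write $f\sim_\pm f'$ if $u\circ f\mp u\circ f'$ is negligible near $0$, and $f\sim f'$ if this holds for some sign. By \eqref{notsmall} the sign is unique. This is an equivalence relation, and signs multiply. The relation and its sign are preserved when both frames are composed with the same element of $O(2)$, or continued along the same path.

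\emph{Step 1: reflection in $H$.} Take a frame $f$ centred at an interior point of $H$, in which $H$ lies on the axis $x_2=0$, and let $\mathsf r(x_1,x_2)=(x_1,-x_2)$. The wave $w=u\circ f+u\circ f\circ\mathsf r$ is even in $x_2$, so
$$w(x_1,x_2)=\sum_{k\ge0}\frac{(-1)^kx_2^{2k}}{(2k)!}(\partial_1^2+h^{-2})^kw(x_1,0).$$
By the two-constants theorem, $w(\cdot,0)$ is negligible on a complex disc. Near $0$, Cauchy's estimates bound the series by $Ce^{C/h}$ times the supremum over this disc. Hence $f\sim_-f\circ\mathsf r$.

\emph{Step 2: the classes have bounded size.} Hypothesis (ii) of Lemma \ref{holonomy} always holds for negligibility. Since $X$ is not crystallographic, hypothesis (i) fails at some cone point $A$. Fix a frame $f_0$. By \eqref{nofix} there are two polygonal paths, with distinct endpoints $y_1,y_2$, along which $f_0$ continues until it arrives at $A$. We may assume that each has an interior vertex.

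Let $f'\sim f_0$. Move the interior vertices slightly, so that the paths avoid $Z_{f'}$ except possibly at their ends. We claim that $f'$ arrives at a cone point along each path. Otherwise the continuation of $u\circ f'$ is single-valued near $y_i$. Going once around $y_i$, we find that $u(r,\varphi+2\pi)-u(r,\varphi)$ is negligible near one point of the cone at $A$, and hence near all of them. This contradicts the choice of $A$.

Fix a geodesic triangulation of $X$ whose vertices include $\Sigma$. The two paths have bounded length and a bounded number of sides, so their images under $f'$ cross a bounded number of triangles. Given the triangle containing $f'(0)$, the cone points at their ends therefore have only finitely many possible developed positions. A plane isometry is determined up to two choices by its values at $y_1$ and $y_2$. So there are finitely many possible $f'$.

The bound obtained is uniform for $f_0$ in a small open set of frames. Any finite set of distinct equivalent frames can be moved, by an element of $O(2)$ and a generic path, so that its first member lies in that open set. The frames remain distinct, because continuation is reversible. Thus the sizes of the classes have a finite maximum $d$.

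\emph{Step 3: averaging.} Let $G\subset X^*$ be the set of centres of frames whose class has $d$ elements. Short translations preserve the relation, so $G$ is open. Let $f_1,\dots,f_d$ be one such class. It can be continued along a generic path to any point of the plane outside $\bigcup_iZ_{f_i}$. Hence every point of $X^*\setminus G$ is the image of a point of this countable set under some continuation of $f_1$. So $X\setminus G$ is compact and countable. For $x\in G$ choose a frame $f'$ centred at $x$, and put
$$\Pi u(x)=\frac1d\sum_{f''\sim_\pm f'}\pm\,u(f''(0)).$$
This does not depend on the choice of $f'$. For each $h$ it is a bounded solution of $(h^2\Delta+1)\Pi u=0$ on $G$. A compact countable set has zero capacity, so $\Pi u$ extends to an element of the same eigenspace of $X$ as $u$.

By construction, $\Pi u\circ f'=\pm\Pi u\circ f''$ whenever $f'\sim_\pm f''$. Thus $\Pi u$ has the same parity as $u$ under the involution of the double. By Step 1 and analyticity it vanishes on $H$. So $\Pi u\in\ncal_\lambda$, and $\|u-\Pi u\|_{L^2}\ge1$. On the other hand, the eigenfunctions $u-\Pi u$ are negligible near each point of $G$. This contradicts \eqref{notsmall} and proves \eqref{distbound}.

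Finally, suppose that $\phi_\lambda\notin\ncal_\lambda$. Subtracting its projection onto $\ncal_\lambda$ and normalizing does not change its zeros on $H$. The resulting function is at least $e^{-C\lambda}$ in modulus somewhere on $H$. By \eqref{tube} it is at most $e^{C\lambda}$ on a fixed complex neighbourhood of $H$. Jensen's formula gives $n(\lambda,H)\le C\lambda$. \qed

\section{Analysis near the cone points: proof of Proposition \ref{key}}\label{corners}

Let $A$ be a cone point of angle $\alpha$. We refer to the ray $\varphi=\theta$ from $A$ as the ray $\theta$. Since $u$ is real, the darkness of a ray does not depend on its orientation. Proposition \ref{key} follows from the next two lemmas, whose proofs use only Lemmas \ref{bessel} and \ref{dark}.

\subsection{A pair of opposite dark rays}

\begin{lem}\label{pair}
If some ray from $A$ is dark, then for some $\theta$ the rays $\theta$ and $\theta+\pi$ are both dark.
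\end{lem}

\begin{proof}
On the sector $\theta\le\varphi\le\theta+\pi$ use the coordinates $t+ip=re^{i(\varphi-\theta)}$. For $p>0$ near $0$, let $\gamma_{\theta,p}$ be the geodesic $t\mapsto(t,p)$, and let $\gamma_{\theta,0}$ be the ray $\theta$. Darkness is an open condition and is constant along geodesics. So there are $\epsilon>0$ and an open interval $J$, of length less than $\alpha$, such that for $\theta\in J$ the ray $\theta+\pi$ and all $\gamma_{\theta,p}$ with $0<p<\epsilon$ are dark. Suppose that none of the rays $\theta\in J$ is dark.

Call $(\theta,t,p)\in J\times(0,\infty)\times(0,\epsilon)$ a \emph{hit} if the map $(t',p')\mapsto\gamma_{\theta,p'}(t')$ is defined on the rectangle $[0,t]\times[0,p]$ and meets $\Sigma$ exactly at $(0,0)$ and $(t,p)$. The direction from which $\gamma_{\theta,p}$ arrives at its cone point is an element of $\Lambda$, the disjoint union of the circles of directions at all cone points. The total length $|\Lambda|$ is finite.

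\emph{Distinct hits have distinct arrival directions.} Start from the arriving vector just before the cone point, and translate it perpendicularly towards the bottom of the rectangle. It stays dark until it has moved the distance $p$. There it is tangent to $\gamma_{\theta,0}$ and is not dark. So the arrival direction determines $p$ and a vector on $\gamma_{\theta,0}$. Following that vector backwards to $\Sigma$ determines $t$ and $\theta$.

\emph{Almost every $\theta$ has finitely many hits.} The diagonal of a hit is the ray $\psi=\theta+\arctan(p/t)$, which ends in $\Sigma$. There are countably many such $\psi\in\R$, and $(\theta,\psi)$ determines the hit. For fixed $\psi$, the set $J_\psi$ of those $\theta$ which give a hit is open. The top side makes the angle $\psi-\theta$ with the fixed diagonal, so the arrival direction is a local isometry $J_\psi\to\Lambda$. These maps are injective and have disjoint images. Hence
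$$\sum_\psi|J_\psi|\le|\Lambda|<\infty,$$
and almost every $\theta$ lies in finitely many $J_\psi$.

Take such a $\theta$ for which, in addition, $\gamma_{\theta,0}$ never returns to $\Sigma$. Choose $p_0\in(0,\epsilon)$ less than the heights of all its hits. Then
\begin{equation}\label{free}
\gamma_{\theta,p}(t)\notin\Sigma\qquad\text{for all }t>0,\ 0\le p\le p_0 .
\end{equation}
Otherwise the first time at which one of these geodesics reaches $\Sigma$, together with the least such $p$, would give another hit.

So for some fixed $p_0$, the set of $\theta$ satisfying \eqref{free} has positive outer measure. Let $\theta^*$ be a point of outer density of it. If $\theta$ satisfies \eqref{free}, the rays in $[\theta,\theta+p_0/T]$ stay in the strip up to time $T$, and so avoid $\Sigma$. Given $K$, these intervals cover $[\theta^*,\theta^*+K/T]$ when $T$ is large. Thus an open sector of radius $T$ and opening $K/T$ is isometrically immersed in $X^*$. It contains a disc of radius $K/5$, whose centre is at distance at least $K/5$ from $\Sigma$. For large $K$ this is impossible, because $X$ is compact.
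\end{proof}

\subsection{Absence of diffraction}
The proof of the last lemma exploits the factor $e^{-i\pi|\mu|}$ by which a cone scatters the angular mode $\mu$, familiar from the work of Cheeger and Taylor \cite{CT}. On modes of one sign, this factor is an exact rotation by $\pi$.

\begin{lem}\label{hardy}
If the rays $\theta$ and $\theta+\pi$ from $A$ are dark, then $A$ is transparent.
\end{lem}

\begin{proof}
Expand $u$ as in \eqref{FB}. For real $\varphi$, the function $r\mapsto e^{-ir/h}u(r,\varphi)$ is holomorphic and $O(h^{-N})$ on the half-disc $|r|<R/10$, $\Im r<0$, by Lemma \ref{bessel}(c). For $\varphi$ near $\theta$ or $\theta+\pi$, darkness says that it is small on a fixed disc just below the positive axis. By the two-constants theorem, it is then small at $r=-is$, where $s=R/20$. Since $J_\nu(-ix)=e^{-i\pi\nu/2}I_\nu(x)$, its value there is
$$G(\varphi)=\sum_\mu c_\mu b_\mu e^{-i\pi|\mu|/2}e^{i\mu\varphi},\qquad b_\mu=e^{-s/h}I_{|\mu|}(s/h)>0 .$$
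Thus $G$ is $O(h^{-N})$ on $\R$, and it is small near $\theta$ and near $\theta+\pi$.

Since $u$ is real, $\bar c_\mu=c_{-\mu}$. The modes $\mu\ge0$ therefore cancel in the difference
\begin{equation}\label{onesided}
G(\varphi+\pi)-\overline{G(\varphi)}=-2i\sum_{\mu<0}c_\mu b_\mu e^{-i\pi|\mu|/2}\sin(\pi|\mu|)\,e^{i\mu\varphi}.
\end{equation}
The right side is a holomorphic function of $\zeta=e^{-2\pi i\varphi/\alpha}$ in the unit disc, continuous up to the boundary. It is $O(h^{-N})$ on the circle and small on an arc. By subharmonicity of the logarithm of its modulus, it is small on $|\zeta|=1/2$. Cauchy's estimates, and the symmetry $\bar c_\mu=c_{-\mu}$, give
$$b_\mu|c_\mu\sin\pi\mu|\le Ce^{C|\mu|-c/h}\qquad\text{for all }\mu .$$
Keeping only the term $k=\lfloor x/2\rfloor$ in the series
$$I_\nu(x)=\sum_{k\ge0}\frac{(x/2)^{2k+\nu}}{k!\,\Gamma(k+\nu+1)},$$
we get $e^{-x}I_\nu(x)\ge c\,2^{-\nu}/x$ for $0\le\nu\le x/2-1$. So for some $\delta\in(0,R)$,
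\begin{equation}\label{nearint}
\max_{|\mu|\le\delta/h}|c_\mu\sin\pi\mu|\quad\text{is small.}
\end{equation}

Let $n(\mu)$ be an integer nearest to $\mu$, so that $|\mu-n(\mu)|\le|\sin\pi\mu|$, and put
$$w_A(re^{i\varphi})=\sum_{|\mu|\le\delta/h}c_\mu J_{|n(\mu)|}(r/h)e^{in(\mu)\varphi}.$$
By Lemma \ref{bessel}(a), this is a wave on the whole plane. For $\nu\ge0$ and $x>0$, Schl\"afli's formula
$$J_\nu(x)=\frac1\pi\int_0^\pi\cos(x\sin t-\nu t)\,dt-\frac{\sin\pi\nu}\pi\int_0^\infty e^{-x\sinh t-\nu t}\,dt$$
gives $|\partial_\nu J_\nu(x)|\le C(1+x^{-1/2})$. Combining this with \eqref{nearint}, and with Lemma \ref{bessel}(b) for $R=\delta$, we obtain
$$|u(r,\varphi)-w_A(re^{i\varphi})|\le C(1+|\varphi|)\,r^{-1/2}e^{-c/h},\qquad0<r<\delta/10,\quad\varphi\in\R .$$
The right side is small in $L^2$ on every sector of finite opening. So $A$ is transparent.
\end{proof}

This completes the proof of Proposition \ref{key}, and with it the proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}.

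\end{document}
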